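\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=28mm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\me}{\mathfrak e}
\newcommand{\Q}{\mathcal Q}
\newcommand{\B}{\mathcal B}
\newcommand{\K}{\mathcal K}
\newcommand{\D}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\grad}{grad}

\title{The blow-up rate at every non-characteristic point\\
for superconformal wave equations with a one-signed source}
\author{Claude}
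\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the focusing semilinear wave equation between the conformal
and the Sobolev exponent. For the nonlinearity $|u|^p$ in dimensions
$2\leq N\leq6$, we prove that every solution with locally finite energy
blows up at the ODE rate at every non-characteristic point. The same
holds for nonnegative solutions when the nonlinearity is $|u|^{p-1}u$.
For sign-changing solutions of that equation, in any dimension, the ODE
bound for the energy norm follows from the ODE bound for the $L^2$ norm
on an arbitrarily thin collar of the light cone. Nothing is assumed about
the profile, and the slope of the cone may be arbitrarily close to one.
The proof rests on a lower bound for the energy flux through null
surfaces. Potential energy which is large compared with the mass must
concentrate on sets of space-time dimension less than three. There the
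averaged energy--momentum tensor has rank at most two, and above the
conformal exponent this forces the dominant energy condition. The
exponent in the flux estimate cannot be improved.
\end{abstract}

\noindent\textbf{Keywords.}
Semilinear wave equation; blow-up rate; superconformal exponent;
dominant energy condition; divergence-free measures.

\section{Introduction}

We study real solutions of
\begin{equation}\label{eq:nlw}
u_{tt}-\Delta u=f(u),\qquad N\geq2,\qquad
p_c:=\frac{N+3}{N-1}\leq p<p_S:=\frac{N+2}{N-2},
\end{equation}
where $p_S=\infty$ if $N=2$, and $f$ is one of the two functions
\[
f(u)=|u|^{p-1}u,\qquad f(u)=|u|^p .
\]
Data in $H^1_{\mathrm{loc}}\times L^2_{\mathrm{loc}}$ determine a maximal
solution on a domain $D=\{(t,x):0\leq t<T(x)\}$, with $T$ either infinite
or $1$-Lipschitz \cite{Alinhac}. A point $x_0$ with $T_0=T(x_0)<\infty$
is non-characteristic if
\begin{equation}\label{eq:nc}
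\{(t,x):t_0\leq t<T_0-\delta_0|x-x_0|\}\subset D
\end{equation}
for some $\delta_0\in(0,1)$ and $t_0<T_0$. Put
\begin{equation}\label{eq:par}
k=\frac2{p-1},\qquad \theta=2k+2-N\in(0,1],\qquad
\sigma_*=\frac{N-2}{k}\in[0,2).
\end{equation}
The similarity variables at $x_0$ are
\[
y=\frac{x-x_0}{T_0-t},\qquad s=-\log(T_0-t),\qquad
w(s,y)=(T_0-t)^ku(t,x).
\]
With $B_A=\{|y|<A\}$ and $1\leq A<\delta_0^{-1}$, let
\[
M_A(s)^2=\|w(s)\|_{H^1(B_A)}^2+\|w_s(s)\|_{L^2(B_A)}^2 .
\]
Blow-up takes place at the rate of the equation $U''=U^p$ when $M_A$
stays bounded. Merle and Zaag proved that this is so for $p\leq p_c$.
For $p_c<p<p_S$ the question has remained open; see
\cite{MZ15,Zaag,Kaabi}. We answer it for $f(u)=|u|^p$ and for solutions
bounded from below, in dimensions up to six. In all other cases we reduce
it to an estimate which involves no derivatives.

\subsection{Main results}

\begin{theorem}[Blow-up bound for a one-signed source]\label{thm:bound}
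Let $2\leq N\leq6$, assume \eqref{eq:nc}, and let
$1\leq A<\delta_0^{-1}$. Suppose that either
\begin{enumerate}
\item[(a)] $f(u)=|u|^p$, or
\item[(b)] $f(u)=|u|^{p-1}u$ and $u\geq-K_0(T_0-t)^{-k}$ in the cone
\eqref{eq:nc}, for some $K_0\geq0$.
\end{enumerate}
Then $\limsup_{s\to\infty}M_A(s)\leq C$. Equivalently, for all
sufficiently small $\tau=T_0-t$,
\begin{equation}\label{eq:physical}
\tau^{k-N/2}\|u(t)\|_{L^2(B(x_0,A\tau))}
+\tau^{k+1-N/2}\|(u_t,\nabla u)(t)\|_{L^2(B(x_0,A\tau))}\leq C'.
\end{equation}
The constants depend only on $N,p,\delta_0,A$, and on $K_0$ in case (b).
\end{theorem}

In case (a) the data are arbitrary and $u$ may change sign.
Case (b) contains all nonnegative solutions. For $N\leq3$ these include
every solution whose data have a nonnegative free evolution, because the
fundamental solution is positive. The rate is exact: for $A>1$ the
quantity $M_A(s)$ has a positive lower bound, since otherwise the small
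data theory would continue $u$ past $(T_0,x_0)$.

Theorem~\ref{thm:bound} is deduced from a criterion which holds in every
dimension and requires no sign condition.

\begin{theorem}[The $L^2$ rate implies the energy rate]\label{thm:criterion}
Let $N\geq2$, let $f$ be either nonlinearity, and assume \eqref{eq:nc}.
Suppose that, for some $A_0\in(1,\delta_0^{-1})$ and some
$\sigma>\sigma_*$,
\begin{equation}\label{eq:hyp}
\limsup_{s\to\infty}\int_s^{s+1}\int_{1<|y|<A_0}|w|^\sigma\,dy\,ds'
\leq\Lambda<\infty .
\end{equation}
Then $\limsup_{s\to\infty}M_A(s)\leq C$ for every
$A\in[1,\delta_0^{-1})$, where $C$ depends only on
$N,p,\delta_0,A_0,A,\sigma,\Lambda$.
\end{theorem}

The value $\sigma=2$ is always allowed, and with this value
\eqref{eq:hyp} is also necessary for the conclusion. We do not prove
\eqref{eq:hyp} for arbitrary sign-changing solutions with
$f(u)=|u|^{p-1}u$. For those solutions the rate problem is reduced, but
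not solved.

Both theorems come from a local estimate which makes no reference to
blow-up. Write
\[
F=\frac{uf(u)}{p+1},\qquad e=u_t^2+|\nabla u|^2+|u|^{p+1}.
\]
A vector $Y=(Y^0,Y')\in\R^{1+N}$ is \emph{future causal} if
$|Y'|\leq Y^0$. The energy flux in the direction $Y$ is
\begin{equation}\label{eq:flux}
\Theta(\partial_t,Y)
=Y^0\Bigl(\frac12u_t^2+\frac12|\nabla u|^2-F\Bigr)+u_t\,Y'\cdot\nabla u .
\end{equation}
For a defocusing equation it is nonnegative. For \eqref{eq:nlw} it has no
sign, and its negative part can be as large as $e$.

\begin{theorem}[Lower bound for the flux]\label{thm:flux}
Let $O\subset\R^{1+N}$ be bounded and open, and let
$Y\in C_c(O;\R^{1+N})$ be future causal at every point. Given $\eps>0$
and $0<b<\theta/(2+\theta)$, there is $C$ such that every solution of
\eqref{eq:nlw} on $O$ satisfies
\begin{equation}\label{eq:main-flux}
\int\Theta(\partial_t,Y)\,dt\,dx\geq
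-\eps\int_Oe-C\Bigl(1+\int_Ou^2\Bigr)^{1/b}.
\end{equation}
\end{theorem}

Proposition~\ref{prop:sharp} shows that \eqref{eq:main-flux} fails for
$b>\theta/(2+\theta)$ when $f(u)=|u|^{p-1}u$.

\subsection{Comparison with previous bounds}

The estimates of Merle and Zaag \cite{MZ03,MZ05c,MZ05g} depend on a
Lyapunov functional which is available only for $p\leq p_c$. Above $p_c$,
Killip, Stovall and Vi\c{s}an \cite{KSV} and Hamza and Zaag \cite{HZ13}
derived bounds from the dilation identity. The strongest result of this
kind is in \cite{HZ25}. For $f(u)=|u|^{p-1}u$ it implies that, at
non-characteristic points and for every $\ell>0$,
\[
\int_s^{s+1}\|\nabla w(s')\|_{L^2(B_1)}^2\,ds'
\leq C_\ell\,s^{-\ell}e^{(1-\theta)s}.
\]
This holds without a sign condition, but it allows exponential growth and
is averaged in time. In the setting of Theorem~\ref{thm:bound}, we replace
the right side by a constant and obtain the bound at each time.

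The closest earlier result is due to Kaabi \cite{Kaabi}, whose paper is
the starting point of this one. He obtains \eqref{eq:physical} with $A=1$
when $(w,w_s)$ is close, in a degenerate energy norm on a ball slightly
larger than $B_1$, to a multiple of a Lorentz transform of the ODE
profile. His proof shows that such solutions are bounded in $L^2$ on a
fixed larger ball, so they satisfy \eqref{eq:hyp}.
Theorem~\ref{thm:criterion} also uses a collar, but it involves no
comparison profile, no smallness and no derivatives. In
Theorem~\ref{thm:bound} its hypothesis is derived from the equation.

\subsection{Historical background}

Blow-up for $f(u)=|u|^p$ has been studied since the work of John
\cite{John}, Kato \cite{Kato} and Glassey \cite{Glassey}; for the odd
nonlinearity the basic criterion is Levine's \cite{Levine}.
Caffarelli and Friedman \cite{CF} determined the rate and the regularity
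of the blow-up surface for $N\leq3$, under conditions on the data which
make the solution increase in time. Antonini and Merle \cite{AM}
introduced the Lyapunov functional and found the rate for positive
solutions below the conformal exponent. Theorem~\ref{thm:bound}(b)
treats such solutions up to the Sobolev exponent. The later development
of the subconformal theory is surveyed in \cite{Zaag}. In the
superconformal range, ODE blow-up is known to be stable under small
regular perturbations \cite{Ostermann,Liu,KL}. Those results concern
solutions which start near a known blow-up solution.

\subsection{The argument and further results}

The energy of the ODE solution in a cone section of radius $\tau$ has the
natural size $\tau^{-\theta}$, which diverges. A faster rate therefore
needs a large inflow of energy through the light cone, and
Theorem~\ref{thm:flux} limits that inflow.

The idea behind the flux estimate is a count of dimensions. Suppose that
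$\int u^2\leq1$ and that $E=\int e$ is large. Down to the scale
$r=E^{-1/2}$, the virial identity makes local averages of the
energy--momentum tensor lie close to an explicit cone of matrices. At that
scale, a space-time cube has appreciable potential energy only if it
carries at least $r^{1-\theta}=r^{3-\theta}E$ of the energy. Since
$p<p_S$ means $\theta>0$, the potential energy lives in dimension less
than three. A divergence-free tensor concentrated in this way has rank at
most two. Finally, $p\geq p_c$ is the condition under which the matrices
of rank two in the cone have nonnegative flux.

The link between rank and dimension for divergence-free measures is known
\cite{DPR,ADHR,AR}, and stress tensors were used to study concentration
of energy in \cite{AS}. We need a version for a finite range of scales,
which we prove by a martingale argument. Its division into cubes of small
and large variance follows an idea found in \cite{ASW}. The $L^p$ bound
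which gives Theorem~\ref{thm:bound} is the test function method of
\cite{MP}.

Section~\ref{sec:tensor} contains the identities and the algebra.
Theorem~\ref{thm:flux} is proved in Section~\ref{sec:flux}. After two
auxiliary estimates in Section~\ref{sec:aux}, we prove
Theorems~\ref{thm:criterion} and~\ref{thm:bound} in
Section~\ref{sec:proofs}. The last two sections discuss sharpness and the
questions that remain.

\section{The energy--momentum tensor}\label{sec:tensor}

We write $X=(t,x)$, $\partial u=(u_t,\nabla u)$ and
$\Box=-\partial_t^2+\Delta$. The Minkowski metric is
$g=\operatorname{diag}(-1,1,\dots,1)$, and
$\grad\varphi=(-\varphi_t,\nabla\varphi)$. Traces are taken with respect
to $g$, while all norms are Euclidean. For a nonnegative symmetric
bilinear form $S$ and a number $F$, set
\begin{equation}\label{eq:Theta}
\Theta[S,F]=S-\bigl(\tfrac12\tr S-F\bigr)g .
\end{equation}
The tensor $\Theta$ of a solution corresponds to
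$S=\partial u\otimes\partial u$ and $F=uf(u)/(p+1)$, in agreement with
\eqref{eq:flux}. For future causal $Y$,
\begin{equation}\label{eq:pointwise}
\Theta[S,F](\partial_t,Y)\geq-F\,Y^0 .
\end{equation}
This is the Cauchy--Schwarz inequality when $S$ has rank one, and it
extends to all $S\geq0$ by linearity.

We use two standard facts about energy solutions; see \cite{GV,Kap} and
\cite[Section~2]{KSV}. They require only $p<p_S$, $f(0)=0$ and
$|f'(u)|\leq C|u|^{p-1}$, so they apply to both nonlinearities.
\begin{enumerate}
\item[(L1)] The pair $(u,u_t)$ is locally continuous in time with values
in $H^1\times L^2$. If its norm on $B(x_1,1)$ at time $t_1$ is a
sufficiently small number $\delta$, then the cone
$\{t\geq t_1,\ |x-x_1|<1-(t-t_1)\}$ lies in $D$. In that cone, $u$ agrees
with a solution of norm at most $C\delta$ in
$C([t_1,t_1+1];H^1\times L^2(\R^N))$.
\item[(L2)] Energy and momentum are conserved locally: for every $C^1$
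vector field $Z$ with compact support in the interior of $D$,
\begin{equation}\label{eq:cons}
\int\Theta_{\mu\nu}\,\partial^\mu Z^\nu=0 .
\end{equation}
\end{enumerate}
A \emph{solution on $O$} means a translate or dilate of such a solution
whose domain contains a neighbourhood of $\overline O$. The dilation
$u_r(X)=r^ku(rX)$ satisfies
\begin{equation}\label{eq:scaling}
\int_Oe[u_r]=r^{\theta-1}\int_{rO}e[u],\qquad
\int_Ou_r^2=r^{\theta-3}\int_{rO}u^2 .
\end{equation}

Testing the equation with $\varphi u$, where $\varphi\in C^2_c$, gives the
virial identity
\begin{equation}\label{eq:virial}
\int\varphi\,\bigl(\tr S-(p+1)F\bigr)=\frac12\int u^2\,\Box\varphi .
\end{equation}
It suggests the splitting
\begin{equation}\label{eq:Sigma}
\Theta[S,F]=\Sigma[S]-\frac{\tr S-(p+1)F}{p+1}\,g,\qquad
\Sigma[S]=S-\gamma(\tr S)g,\qquad \gamma=\frac{p-1}{2(p+1)} .
\end{equation}
The range \eqref{eq:nlw} is exactly $\frac1{N+1}\leq\gamma<\frac1N$.

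\begin{lemma}[Small solutions]\label{lem:small}
Let $O'\Subset O$ be bounded open subsets of $\R^{1+N}$. There are
$c,C>0$ such that every solution on $O$ with
$\delta=\|u\|_{H^1(O)}\leq c$ satisfies
\[
\sup_t\int_{\{x:(t,x)\in O'\}}\bigl(|\partial u|^2+u^2\bigr)dx\leq C\delta^2,
\qquad \int_{O'}|u|^{p+1}\leq C\delta^{p+1}.
\]
\end{lemma}

\begin{proof}
Given $X\in\overline{O'}$, there are a ball $B(x_1,\rho)$ and a time
interval $I$ with the following property: $I\times B(x_1,\rho)\subset O$,
and each cone with base $\{t_1\}\times B(x_1,\rho)$, $t_1\in I$, contains
a fixed neighbourhood of $X$. For some $t_1\in I$, the data on the base
have norm at most $|I|^{-1/2}\delta$. Apply (L1) after rescaling, then
Sobolev's inequality, and cover $\overline{O'}$ by finitely many such
neighbourhoods.
\end{proof}

\begin{lemma}[Coercivity after averaging]\label{lem:coercive}
Let $n$ be a smooth timelike vector field near a compact set $\K$. There
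are $c,C>0$ such that, for all solutions near $\K$ and all nonnegative
$\psi\in C^2$ supported in $\K$,
\begin{equation}\label{eq:coercive}
c\int\psi\,e\leq\int\psi\,\Theta(n,n)
+C\int u^2\bigl(\psi+|\partial\psi|+|\partial^2\psi|\bigr).
\end{equation}
For $n=\partial_t$ the constants depend only on $N,p$.
\end{lemma}

\begin{proof}
For $S=\partial u\otimes\partial u$ we have
$\Sigma[S](\partial_t,\partial_t)=(1-\gamma)u_t^2+\gamma|\nabla u|^2$.
By Lorentz covariance, $\Sigma[S](n,n)\geq c|\partial u|^2$ on $\K$.
By \eqref{eq:Sigma} and \eqref{eq:virial} with $\varphi=\psi g(n,n)$, we
obtain \eqref{eq:coercive} with $|\partial u|^2$ in place of $e$.
Now test the equation with $\psi u$ if $f(u)=|u|^{p-1}u$, and with
$\psi|u|$ if $f(u)=|u|^p$. In both cases,
\[
\int\psi|u|^{p+1}\leq\int\psi|\partial u|^2+\frac12\int u^2|\Box\psi| .
\qedhere
\]
\end{proof}

The next lemma is where the conformal exponent enters. Its conclusion is
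the dominant energy condition of general relativity.

\begin{lemma}[Tensors of rank two]\label{lem:rank}
Let $p\geq p_c$ and $S\geq0$. If $\Sigma=\Sigma[S]$ has rank at most two,
then $\Sigma(\partial_t,Y)\geq0$ for every future causal $Y$.
\end{lemma}

\begin{proof}
We have $\Sigma=\Theta[S,F]$ with $F=\tr S/(p+1)$. If $\tr S\leq0$, the
claim follows from \eqref{eq:pointwise}.

Suppose that $\tr S>0$, and let $\mathcal Z\subset\ker\Sigma$ be a
subspace of dimension $N-1$. For $z\in\mathcal Z\setminus\{0\}$,
\[
S(z,\cdot)=\gamma(\tr S)\,g(z,\cdot)\ne0 .
\]
As $S\geq0$, this implies $S(z,z)>0$, and hence $g(z,z)>0$. Thus
$\mathcal Z$ is spacelike. Its $g$-orthogonal complement is spanned by two
future null vectors $n_\pm$ with $g(n_+,n_-)=-1$. Then
$\Sigma(n_\pm,n_\pm)=S(n_\pm,n_\pm)\geq0$. Computing the trace in a basis
adapted to this decomposition gives
\[
2\,\Sigma(n_+,n_-)=-\tr\Sigma=\bigl((N+1)\gamma-1\bigr)\tr S\geq0 .
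\]
Every future causal vector is the sum of an element of $\mathcal Z$ and a
nonnegative combination of $n_+$ and $n_-$. Apply this to $\partial_t$ and
to $Y$.
\end{proof}

\begin{corollary}[Three directions for a negative flux]\label{cor:rank}
For each $\eps>0$ there is $c_\eps>0$ with the following property.
Let $S\geq0$, $|S|\leq1$, $|F|\leq1$, and let $Y$ be future causal with
$|Y|\leq1$. If
\[
\Theta[S,F](\partial_t,Y)\leq-\eps,\qquad |\tr S-(p+1)F|\leq c_\eps,
\]
then $\Theta[S,F]$ has at least three singular values greater than or
equal to $c_\eps$.
\end{corollary}

\begin{proof}
Otherwise a convergent sequence of counterexamples with $c_\eps\to0$
would contradict Lemma~\ref{lem:rank}.
\end{proof}

\section{The flux estimate}\label{sec:flux}

This section proves Theorem~\ref{thm:flux}. We may assume that $|Y|\leq1$
and $\eps<1/4$. Write
\[
\me(G)=\int_Ge,\qquad E=\me(O).
\]
Since $|\Theta|\leq Ce$, estimate \eqref{eq:main-flux} is immediate if $E$
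is bounded by a constant or by $(\int_Ou^2)^{1/b}$. It therefore suffices
to prove
\begin{equation}\label{eq:goal}
\int\Theta(\partial_t,Y)\geq-C_*\eps E
\qquad\text{whenever}\qquad \int_Ou^2\leq E^b,\quad E\geq E_0,
\end{equation}
with $C_*=C_*(N,p)$ and with $E_0$ independent of $u$.

\subsection{Scales and cubes}

The condition on $b$ allows us to fix $\omega>0$ and $\eta\in(0,1)$ with
\begin{equation}\label{eq:omega}
2\omega+b<1,\qquad \omega(2+\theta-4\eta)>1 .
\end{equation}
Put $\beta=\eps\eta$. Choose $r_0<1$ so small that every cube of side
$r_0$ meeting $\supp Y$ lies in $O$, and $Y$ oscillates by at most $\eps$
on it. A large integer $K$ will be fixed in Lemma~\ref{lem:spread}. Let
$r_j=r_0K^{-j}$, and define $m$ by
\begin{equation}\label{eq:m}
E^{-\omega}\leq r_m<KE^{-\omega}.
\end{equation}
All parameters other than $m$ are independent of $u$, and $m\to\infty$ as
$E\to\infty$.

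For $z\in[0,r_0)^{1+N}$, consider the nested grids of half-open cubes of
side $r_j$ with vertices in $z+r_j\mathbb Z^{1+N}$. Let $\B_j$ be the set
of points within distance $\beta r_j$ of the boundary of their cube of
generation $j$. A given point belongs to $\B_j$ for at most a proportion
$2(N+1)\beta$ of the shifts $z$. By Fubini's theorem we can fix $z$ so that
\begin{equation}\label{eq:shift}
\me(\B_m\cap O)+\frac1m\sum_{j<m}\me(\B_j\cap O)\leq4(N+1)\beta E .
\end{equation}
Let $\Omega\subset O$ be the union of the cubes of generation zero which
meet $\supp Y$, and let $\Q_j$ be the family of cubes of generation $j$
inside $\Omega$. For $X\in\Omega$, denote by $Q_j(X)\in\Q_j$ the cube
containing $X$. Define
\[
P(Q)=\frac1{\me(Q)}\int_Q(S,F),\qquad P_j(X)=P(Q_j(X)),
\]
with $P(Q)=0$ if $\me(Q)=0$. Since $|(S,F)|\leq e$, the sequence $(P_j)$
is a martingale for the measure $e\,dX$, and $|P_j|\leq1$. Orthogonality of
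its increments gives
\begin{equation}\label{eq:variance}
\sum_{j\geq0}\int_\Omega|P_{j+6}-P_j|^2\,e\leq6E .
\end{equation}

We call $Q\in\Q_j$ \emph{regular} if
\begin{equation}\label{eq:regular}
\int_Q|P_{j+6}-P_j|^2\,e\leq K^{-10}\me(Q),\qquad
r_j^{-2}\int_Qu^2\leq K^{-10}\me(Q).
\end{equation}
Let $\mathcal I_j$ be the union of the cubes of $\Q_j$ which are not
regular. By \eqref{eq:omega}, \eqref{eq:m} and \eqref{eq:variance},
\begin{equation}\label{eq:irregular}
\sum_{j<m}\me(\mathcal I_j)\leq K^{10}\bigl(6E+r_m^{-2}E^b\bigr)\leq7K^{10}E .
\end{equation}
For a cube $Q$ of any generation, let $Y_Q$ be the value of $Y$ at the
centre of its ancestor in $\Q_0$. We call $Q$ \emph{defective} if
\[
\int_Q\Theta(\partial_t,Y_Q)<-\eps\,\me(Q).
\]

\subsection{A negative flux spreads the energy}

\begin{lemma}[Spreading in three dimensions]\label{lem:spread}
The following holds if $K$ is large in terms of $N,p,\eps,\eta$.
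Let $Q\in\Q_j$ be regular and defective, and let $Q'\in\Q_{j+1}$ be a
subcube of $Q$ which is not contained in $\B_j$. Then
\[
\me(Q')\leq K^{-3+\eta}\,\me(Q).
\]
\end{lemma}

\begin{proof}
We use coordinates in which $Q$ is the unit cube, and derivatives of test
functions refer to these coordinates. Let $\nu$ be the probability measure
on $Q$ proportional to $e\,dX$. Write $\pi=(S,F)/e$, $P(Q)=(S_0,F_0)$ and
$\Theta_0=\Theta[S_0,F_0]$. Note that $S_0\geq0$. For every Lipschitz
function $\psi$ on $Q$,
\begin{equation}\label{eq:freeze}
\Bigl|\int\psi\,\bigl(\pi-P(Q)\bigr)\,d\nu\Bigr|
\leq K^{-5}\|\psi\|_\infty+CK^{-6}\|\partial\psi\|_\infty .
\end{equation}
To see this, replace $\psi$ by its value at the centre of each cube of
$\Q_{j+6}$, which produces the second term. Then $\pi$ can be replaced by
$P_{j+6}$, and the first condition in \eqref{eq:regular} produces the
first term.

We may assume that $\nu(Q')>K^{-3}$. Choose a smooth $\varphi$ with
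$0\leq\varphi\leq1$, equal to one on $Q'$ and supported in the concentric
cube of side $2/K$, such that $|\partial^i\varphi|\leq CK^i$ for
$i\leq2$. If $K\beta$ is large, the translates
$\varphi_h=\varphi(\cdot-h)$ with $|h|\leq\beta/2$ are supported in the
interior of $Q$.

Apply \eqref{eq:virial} to $\varphi$. By \eqref{eq:freeze} and the second
condition in \eqref{eq:regular},
\[
|\tr S_0-(p+1)F_0|\int\varphi\,d\nu\leq CK^{-5}+CK^2K^{-10}.
\]
Hence $|\tr S_0-(p+1)F_0|\leq CK^{-2}$. Since $Q$ is defective,
Corollary~\ref{cor:rank} applies for large $K$. It provides a
three-dimensional subspace $V\subset\R^{1+N}$ in which every unit vector
has the form
\[
v^\mu=g^{\mu\lambda}(\Theta_0)_{\lambda\kappa}\,\xi^\kappa,
\qquad |\xi|\leq c_\eps^{-1}.
\]
Use \eqref{eq:cons} with $Z=\varphi_h\xi$, and then \eqref{eq:freeze} with
$\psi$ equal to the components of $\partial\varphi_h$. This gives
\[
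\Bigl|\int v\cdot\partial\varphi_h\,d\nu\Bigr|\leq Cc_\eps^{-1}K^{-4}
\qquad(v\in V,\ |v|=1,\ |h|\leq\beta/2).
\]
Integrating along the segment from $0$ to $h\in V$, we obtain
\[
\nu(Q')\leq\int\varphi\,d\nu\leq\int\varphi_h\,d\nu+Cc_\eps^{-1}K^{-4}
\qquad(h\in V,\ |h|\leq\beta/2).
\]
At each point, the average of $\varphi_h$ over this three-dimensional ball
of values of $h$ is at most $C(\beta K)^{-3}$. Therefore
\[
\nu(Q')\leq C(\beta K)^{-3}+Cc_\eps^{-1}K^{-4},
\]
which is at most $K^{-3+\eta}$ when $K$ is large.
\end{proof}

\subsection{The stopping argument}

\begin{proof}[Proof of Theorem~\ref{thm:flux}]
Fix $K$ as in Lemma~\ref{lem:spread}. Below, $o(E)$ refers to
$E\to\infty$ and is uniform in $u$.

Let $\mathcal G$ be the union of the cubes in $\Q_m$ which are defective
and have only defective ancestors. The set $\Omega\setminus\mathcal G$ is
a disjoint union of cubes which are not defective, namely the maximal ones
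among the generations $0,\dots,m$. Replace $Y$ by $Y_Q$, at a cost of
$C\eps E$, and use \eqref{eq:pointwise} on $\mathcal G$. We find
\begin{equation}\label{eq:stop}
\int\Theta(\partial_t,Y)\geq-C\eps E-\int_{\mathcal G}|u|^{p+1}.
\end{equation}

We discard three sets of small energy. The first is $\B_m$, which is
controlled by \eqref{eq:shift}. The second is the union $\mathcal J$ of
the cubes $Q\in\Q_m$ with $r_m^{-2}\int_Qu^2>\me(Q)$. It satisfies
\[
\me(\mathcal J)\leq r_m^{-2}E^b\leq E^{2\omega+b}=o(E).
\]
The third is the set $\mathcal H$ of points of $\Omega$ which belong to
$\B_j\cup\mathcal I_j$ for more than $\eta m$ indices $j<m$. By
\eqref{eq:shift}, \eqref{eq:irregular} and Markov's inequality,
\[
\me(\mathcal H)\leq\frac{4(N+1)\beta mE+7K^{10}E}{\eta m}
=4(N+1)\eps E+o(E).
\]

Now let $X\in\mathcal G\setminus(\B_m\cup\mathcal J\cup\mathcal H)$ and
$Q=Q_m(X)$. Lemma~\ref{lem:spread} applies to the pair
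$Q_{j+1}(X)\subset Q_j(X)$ for at least $(1-\eta)m$ indices $j<m$. At the
other steps the energy does not increase. As
$(3-\eta)(1-\eta)\geq3-4\eta$,
\[
\me(Q)\leq(r_m/r_0)^{3-4\eta}E .
\]
Dilate $Q$ to a unit cube. By \eqref{eq:scaling}, and because $Q$ is not
contained in $\mathcal J$, the squared $H^1$ norm of the rescaled solution
is at most $2\lambda_Q$, where
\[
\lambda_Q=r_m^{\theta-1}\me(Q)\leq r_0^{-3}\,r_m^{2+\theta-4\eta}E
\leq r_0^{-3}K^3E^{1-\omega(2+\theta-4\eta)} .
\]
The right side tends to zero by \eqref{eq:omega}. For large $E$,
Lemma~\ref{lem:small} therefore gives
\[
\int_{Q\setminus\B_m}|u|^{p+1}
\leq C_\beta\,r_m^{1-\theta}\lambda_Q^{(p+1)/2}
=C_\beta\,\lambda_Q^{(p-1)/2}\,\me(Q).
\]
The sum over all such cubes is $o(E)$. Adding the three discarded sets, we
obtain $\int_{\mathcal G}|u|^{p+1}\leq C\eps E+o(E)$, with $C$ depending
only on $N$. Together with \eqref{eq:stop}, this proves \eqref{eq:goal}.
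\end{proof}

\section{Propagation and time slices}\label{sec:aux}

We need two further estimates, neither of which uses \eqref{eq:hyp}. The
first propagates energy forward in time with a constant that we do not try
to control. For $a>0$, put
\begin{equation}\label{eq:V}
\mathcal V=\bigl\{(t,x):-2\leq t<\min(-\delta_0|x|,\,a-|x|)\bigr\}.
\end{equation}

\begin{lemma}[Propagation on compact sets]\label{lem:propagation}
For each compact $\K\subset\mathcal V\cap\{t\geq-7/4\}$ there is $C$ such
that every solution defined on $\mathcal V$ satisfies
\[
\int_\K e\leq C\Bigl(1+\int_{\mathcal V\cap\{t<-7/4\}}e\Bigr).
\]
\end{lemma}

\begin{proof}
Choose a smooth function $H(x)$ with $\sup|\nabla H|<1$ such that
$\K\subset\{t<H(x)\}$ and $\{-2\leq t\leq H(x)\}$ is a compact subset of
$\mathcal V$. One obtains $H$ by mollifying
$\min(-\delta_0|x|,\,a-(1-\eps_1)|x|)-\eps_2$, with
$0<\eps_1\ll\eps_2\ll1$.

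Let $h=H(x)-t$, and let $n=\grad h$, which is timelike. Take a smooth
$\chi(t)\in[0,1]$ which vanishes for $t\leq-15/8$ and equals one for
$t\geq-7/4$. For a large integer $\ell$, apply \eqref{eq:cons} to
$Z=\chi h_+^\ell n$. With $\psi=\chi h_+^{\ell-1}$ and
$I=1+\int_{\mathcal V\cap\{t<-7/4\}}e$, this yields
\[
\ell\int\psi\,\Theta(n,n)\leq C_1\int\psi\,e+C_\ell I,
\]
where $C_1$ does not depend on $\ell$. Lemma~\ref{lem:coercive} and the
inequality $u^2\leq1+e$ then give
\[
(c\ell-C_1)\int\psi\,e\leq C_\ell\int\chi h_+^{\ell-3}u^2+C_\ell I .
\]
Fix $\ell$ with $c\ell-C_1\geq1$ and $(\ell-3)(p+1)\geq2(\ell-1)$.
By Young's inequality,
$C_\ell h_+^{\ell-3}u^2\leq\frac12h_+^{\ell-1}|u|^{p+1}+C$ on the support
of $\psi$. Hence $\int\psi e\leq CI$. The weight $\psi$ has a positive
lower bound on $\K$.
\end{proof}

The second estimate turns a space-time bound into a bound at each time.
It uses the fact that $\Theta(L,L)\geq0$ for null $L$, whatever the sign
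of $F$.

\begin{lemma}[Bounds on time slices]\label{lem:slices}
Let $O'\Subset O$ be bounded and open, and let $E\geq1$. There is
$C=C(O,O',N,p,E)$ such that every solution on $O$ with $\int_Oe\leq E$
satisfies
\[
\sup_t\int_{\{x:(t,x)\in O'\}}\bigl(|\partial u|^2+u^2\bigr)dx\leq C .
\]
\end{lemma}

\begin{proof}
Take a nonnegative $\chi\in C_c^\infty(O)$ equal to one near
$\overline{O'}$. Let $X_1\in O'$, let $r>0$ be small, and write $U_r$ for
the space-time ball of centre $X_1$ and radius $r$. For a null vector $L$
with $|L|=1$, apply \eqref{eq:cons} to
\[
Z=\chi\,\arctan\bigl(g(L,X-X_1)/r\bigr)\,L .
\]
When the derivative falls on the arctangent, it produces a positive
multiple of $\Theta(L,L)=(L\cdot\partial u)^2$, and the multiple is at
least $1/(2r)$ on $U_r$. The other term is bounded by $Ce$. Summing over a
basis of null vectors, we obtain
\[
\int_{U_r}|\partial u|^2\leq CEr .
\]
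By Poincar\'e's inequality, the means of $u$ over $U_r$ and $U_{r/2}$
differ by at most $CE^{1/2}r^{1-N/2}$. At a fixed radius the mean is at
most $CE^{1/2}$. Summing over dyadic radii and using Poincar\'e's
inequality again gives
\[
r^{\theta-1}\int_{U_r}\bigl(|\partial u|^2+r^{-2}u^2\bigr)
\leq CE\,r^\theta|\log r|^2 .
\]
Since $\theta>0$, we can fix $r$ so that the right side is small.
By \eqref{eq:scaling}, Lemma~\ref{lem:small} bounds the time slices of
$U_{r/2}$. Finitely many of these balls cover $O'$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

Translate $(T_0,x_0)$ to the origin. For small $\tau$, the dilate
$u_\tau(X)=\tau^ku(\tau X)$ is defined on $\{-3\leq t<-\delta_0|x|\}$, and
\begin{equation}\label{eq:dilate}
u_\tau(t,x)=|t|^{-k}\,w\bigl(-\log(\tau|t|),\,x/|t|\bigr).
\end{equation}

\subsection{The criterion}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
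By H\"older's inequality we may assume that $\sigma_*<\sigma\leq2$. Put
$a=(A_0-1)/12$ and define
\[
W(\tau)=\{\tau<-t<2\tau,\ |x|+t<a\tau\},\qquad
\D(\tau)=\tau^{\theta-1}\int_{W(\tau)}e[u] .
\]
We shall find $r\in(0,1/4)$ and $C$ such that, for all small $\tau$,
\begin{equation}\label{eq:contract}
\D(r\tau)\leq\tfrac12\D(\tau)+C .
\end{equation}
In Steps 1 and 2 we replace $u$ by $u_\tau$, which reduces the claim to
$\tau=1$. Constants without a subscript do not depend on $r$.

\medskip\noindent
\emph{Step 1: the energy identity.} The set
\[
\K=\{-7/4\leq t\leq-r/4,\ |x|+t\leq3ar\}
\]
lies in $\{|x|\leq A_0|t|\}$ and is a compact subset of the region
$\mathcal V$ in \eqref{eq:V}. Moreover,
$\mathcal V\cap\{t<-7/4\}\subset W(1)$ up to a null set. By
Lemma~\ref{lem:propagation},
\begin{equation}\label{eq:E}
E:=\int_\K e\leq C_r\bigl(1+\D(1)\bigr).
\end{equation}

Let $\zeta$ be smooth and nonincreasing, equal to one on $(-\infty,ar]$
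and to zero on $[2ar,\infty)$. Let $\chi$ be a smooth function supported
in $[-3/2,-r/2]$ with the following properties. It rises from zero to one
on $[-3/2,-1]$, with $\chi'\leq4$. It equals one on $[-1,-3r]$ and is
nonincreasing afterwards, with $\chi'\leq-1/(4r)$ on $[-2r,-r]$.
For $\varphi=\chi(t)\zeta(|x|+t)$ we have
\[
\grad\varphi=-\chi'\zeta\,\partial_t+Y,\qquad
Y=-\chi\zeta'\,\bigl(1,-x/|x|\bigr).
\]
The field $Y$ is future causal. It has compact support in the open set
$O=\operatorname{int}\K\cap\{|x|+t>0\}$, and $O$ lies in the collar
$\{|t|<|x|<A_0|t|\}$.

Identity \eqref{eq:cons} with $Z=\varphi\,\partial_t$ reads
\[
\int_{t>-3r}|\chi'|\zeta\,\Theta(\partial_t,\partial_t)
=\int_{t<-1}\chi'\zeta\,\Theta(\partial_t,\partial_t)-\int\Theta(\partial_t,Y).
\]
The first term on the right is at most $C\D(1)$. On the left, the weight
is smooth, nonnegative and at least $1/(4r)$ on $W(r)$.
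Lemma~\ref{lem:coercive} therefore gives
\begin{equation}\label{eq:step1}
\frac cr\int_{W(r)}e\leq C\D(1)-\int\Theta(\partial_t,Y)+C_r\int_\K u^2 .
\end{equation}

\medskip\noindent
\emph{Step 2: the inflow.} By \eqref{eq:hyp} and \eqref{eq:dilate}, we have
$\int_O|u|^\sigma\leq C_r(1+\Lambda)$ once the original $\tau$ is small.
Interpolation between $L^\sigma$ and $L^{p+1}$ yields
\[
\int_Ou^2\leq C_{r,\Lambda}\,E^{b_0},\qquad b_0=\frac{2-\sigma}{p+1-\sigma}.
\]
Since $1-b_0=2/(2k+2-k\sigma)$ and $2+\theta=2k+2-(N-2)$,
\[
b_0<\frac\theta{2+\theta}
\quad\Longleftrightarrow\quad k\sigma>N-2
\quad\Longleftrightarrow\quad \sigma>\sigma_* .
\]
Fix $b$ strictly between $b_0$ and $\theta/(2+\theta)$, and let $\eps>0$.
Theorem~\ref{thm:flux} and Young's inequality give
\[
-\int\Theta(\partial_t,Y)\leq\eps E+C_{r,\eps,\Lambda}\bigl(1+E^{b_0/b}\bigr)
\leq2\eps E+C_{r,\eps,\Lambda}.
\]
Also $C_r\int_\K u^2\leq\eps E+C_{r,\eps}$. Insert these bounds and
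\eqref{eq:E} into \eqref{eq:step1}, and multiply by $r^\theta/c$. The
result is
\[
\D(r)\leq\bigl(Cr^\theta+C_r\eps\bigr)\D(1)+C_{r,\eps,\Lambda}.
\]
Choose $r$ so that $Cr^\theta\leq1/4$, and then $\eps$ so that
$C_r\eps\leq1/4$. This proves \eqref{eq:contract}.

\medskip\noindent
\emph{Step 3: conclusion.} Return to the original solution. Suppose that
\eqref{eq:contract} holds for $\tau\leq\tau_0$. The function $\D$ is
bounded on $[r\tau_0,\tau_0]$, because the corresponding regions lie in a
compact subset of the domain of $u$. Iterating \eqref{eq:contract}, we get
$\limsup_{\tau\to0}\D(\tau)\leq2C$.

Given $A$, fix $A'\in(A,\delta_0^{-1})$ and $\rho\in(0,1/2)$ with
$2\rho(A'-1)<a$. The compact set
\[
\K'=\{\rho/2\leq-t\leq2\rho,\ |x|\leq A'|t|\}
\]
lies in $\mathcal V$. By Lemma~\ref{lem:propagation},
$\int_{\K'}e[u_\tau]\leq C$ for small $\tau$. Lemma~\ref{lem:slices} then
bounds $(u_\tau,\partial_tu_\tau)$ in $H^1\times L^2$ of the ball
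$|x|<A\rho$ at time $t=-\rho$. By \eqref{eq:dilate}, this is the required
bound on $M_A(-\log(\rho\tau))$.
\end{proof}

\subsection{The bound for a one-signed source}

\begin{proof}[Proof of Theorem~\ref{thm:bound}]
Put $A_0=(1+\delta_0^{-1})/2$. Choose a nonnegative
$\varphi\in C_c^\infty(\{-2<t<-\delta_0|x|\})$ which equals one on the set
where $1/3\leq-t\leq1$ and $|x|\leq A_0|t|$. In both cases (a) and (b),
\[
f(u_\tau)\geq|u_\tau|^p-C\qquad\text{on }\supp\varphi,
\]
uniformly for small $\tau$. Test the equation with $\varphi^\ell$, where
$\ell\geq2p/(p-1)$ is an integer. Young's inequality gives
\[
\int\varphi^\ell|u_\tau|^p\leq C+C\int\varphi^{\ell-2}|u_\tau|
\leq C+\frac12\int\varphi^\ell|u_\tau|^p .
\]
By \eqref{eq:dilate}, condition \eqref{eq:hyp} holds with $\sigma=p$, and
$\Lambda$ depends only on $N,p,\delta_0,K_0$.

It remains to check that $p>\sigma_*$. As $kp=k+2$, this means $k>N-4$.
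For $N\leq6$ it follows from $p<p_S$, since then $k>(N-2)/2\geq N-4$.
Theorem~\ref{thm:criterion} now bounds $M_A$. The equivalence with
\eqref{eq:physical} follows from
$(T_0-t)^{k+1}u_t=w_s+kw+y\cdot\nabla w$.
\end{proof}

\section{The limit of the flux estimate}\label{sec:sharp}

Solutions which oscillate on a three-dimensional plane in space-time do
carry a negative flux.

\begin{proposition}[Oscillating sheets]\label{prop:sharp}
Let $f(u)=|u|^{p-1}u$. There are $O$, $Y$, $c>0$ and solutions
$u^\lambda$, $\lambda\to\infty$, such that
\[
\int_Oe\leq C\lambda^{2+\theta},\qquad
\int_O(u^\lambda)^2\leq C\lambda^\theta,\qquad
\int\Theta(\partial_t,Y)\leq-c\lambda^{2+\theta}.
\]
In particular, Theorem~\ref{thm:flux} is false for
$b>\theta/(2+\theta)$.
\end{proposition}

\begin{proof}
The exponent $p$ is Sobolev subcritical in dimension $N-1$. Hence
$-\Delta U=U^p$ has a positive solution
$U\in H^1_0((0,\pi)\times\R^{N-2})$; see \cite{Esteban,Lions}. Extend $U$
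to an odd $2\pi$-periodic function of its first variable. Regard it as a
solution of \eqref{eq:nlw} which depends on $(x_1,x_3,\dots,x_N)$ only.

Let $\langle\cdot\rangle$ denote integration over
$(0,2\pi)\times\R^{N-2}$, and put
$J=\langle|\nabla U|^2\rangle=\langle|U|^{p+1}\rangle$. Then
$\langle\Theta\rangle=\langle S\rangle-\gamma Jg$. For $i\geq3$,
integrating the conservation law against $x_i\partial_i$ gives
$\langle\Theta_{ii}\rangle=0$, that is, $\langle S_{ii}\rangle=\gamma J$.
It follows that
\[
\langle\Theta_{00}\rangle=\gamma J,\qquad \langle\Theta_{01}\rangle=0,\qquad
\langle\Theta_{11}\rangle=\bigl(1-(N-1)\gamma\bigr)J>\gamma J,
\]
where the inequality is $p<p_S$. Thus $\langle\Theta\rangle(n,L)<0$ for
$L=\partial_t-\partial_1$ and
$n=\cosh\alpha\,\partial_t+\sinh\alpha\,\partial_1$, if $\alpha$ is large.

Set $u^\lambda(X)=\lambda^kU(\lambda X)$. The two upper bounds follow by
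scaling. The tensors $\lambda^{-2-\theta}\Theta[u^\lambda]$ converge
weakly to $\langle\Theta\rangle/(2\pi)$ times Lebesgue measure on the
$(t,x_1,x_2)$-plane. Take $Y=\varphi L$, where $\varphi\geq0$ is a bump
function with $\varphi(0)>0$, and apply the Lorentz transformation which
sends $n$ to $\partial_t$.
\end{proof}

\section{Horizons}\label{sec:horizons}

The points below are questions, not results.

\subsection{Sign-changing solutions}

By Theorem~\ref{thm:criterion}, a solution which violates the ODE rate at
a non-characteristic point must be unbounded in $L^2$ on every collar of
the light cone. For $N\leq6$, Theorem~\ref{thm:bound}(b), applied to $u$
and to $-u$, shows that $w$ must also be unbounded both above and below.
The sheets of Proposition~\ref{prop:sharp} show how rapid oscillation can
bring energy into a cone. What remains to be decided is whether the
equation can sustain this inflow over infinitely many scales.

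\subsection{Higher dimensions}

For $N\geq7$ we have $p\leq\sigma_*$ throughout \eqref{eq:nlw}, so the
$L^p$ bound no longer excludes tensors of rank three. The examples of
Section~\ref{sec:sharp} change sign, and we know of no counterpart for a
one-signed source. A Liouville theorem which rules out such counterparts
would be the natural way to remove the restriction $N\leq6$.

\subsection{Profiles}

Theorem~\ref{thm:bound} gives bounds which are uniform in the solution, so
one can study limits of the dilates $u_\tau$. It is natural to ask whether,
for a one-signed source and $p<p_S$, every such limit is a Lorentz
transform of the ODE solution. A positive answer would be the main step
towards the regularity theorem of Caffarelli and Friedman without their
monotonicity assumption.

\end{document}
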